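\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}\newcommand{\bc}{\mathbf c}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\diag}{diag}

\begin{document}
\pagestyle{plain}
\title{Absolutely Continuous Spectrum Without Reducibility for Multi-Frequency Quasi-Periodic Schr\"odinger Operators}
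\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth one-frequency Schr\"odinger operator with Diophantine frequency, almost every energy either has positive Lyapunov exponent or is reducible. We show that this dichotomy, due to Avila--Krikorian and Fayad--Krikorian, is false for two or more frequencies. We construct a $C^\infty$ sampling function and a Diophantine frequency vector such that, on a set of energies of positive measure, the transfer matrices are bounded but there is no Bloch wave, not even a measurable one. The same construction gives an entire sampling function and a Brjuno frequency vector for which these energies are also critical. So critical energies can have positive measure and carry absolutely continuous spectrum, which is impossible with one frequency.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

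We study the operators
\[
(H_{v,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+v(\theta+n\alpha)u_n
\]
on $\ell^2(\Z)$, where $v:\T^d\to\R$ and $\alpha,\theta\in\R^d$. The Schr\"odinger cocycle and the transfer matrices at energy $E$ are
\[
S_E^v(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},\qquad M_N(x)=S_E^v(x+(N-1)\alpha)\cdots S_E^v(x).
\]
The Lyapunov exponent is $L(E)=\lim N^{-1}\int\log\|M_N\|\,dx$. We call $E$ \emph{reducible} if $B(x+\alpha)^{-1}S_E^v(x)B(x)$ is constant for some continuous $B:2\T^d\to \mathrm{SL}(2,\R)$. A \emph{Bloch wave} is a measurable $U:2\T^d\to\C^2$, not a.e.\ zero, such that $S_E^v(x)U(x)=\zeta U(x+\alpha)$ a.e.\ for some $\zeta\in\C$. Any conjugacy to a constant, even a measurable one, produces a Bloch wave.

Write $\|t\|=\operatorname{dist}(t,\Z)$. The vector $\alpha$ is \emph{Diophantine}, $\alpha\in\mathrm{DC}_d$, if $\|k\cdot\alpha\|\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\ne0$. Since Dinaburg--Sinai \cite{DS} and Eliasson \cite{E}, absolutely continuous spectrum for these operators has been understood through reducibility. If $\alpha\in\mathrm{DC}_d$ and $v$ is regular and small in terms of $\alpha$, then almost every energy is reducible; see \cite{E,CG}. This local theory holds for every $d$.

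For $d=1$ there is a global statement, with no smallness assumption:
\begin{equation}\label{D}
\text{for Lebesgue almost every $E$, either $L(E)>0$ or $E$ is reducible.}
\end{equation}
Avila and Krikorian \cite{AK} proved \eqref{D} for $v\in C^\infty$ and recurrent Diophantine $\alpha$. Fayad and Krikorian \cite{FK} extended it to all Diophantine $\alpha$.

For analytic $v$ more is known. Following Avila's global theory \cite{A1}, an energy with $L(E)=0$ is \emph{subcritical} if the Lyapunov exponent of $S_E^v(\cdot+iy)$ vanishes for all small $y\in\R^d$, and \emph{critical} otherwise. Avila, Fayad and Krikorian \cite{AFK} showed that for $d=1$ and any irrational $\alpha$, at almost every energy with $L(E)=0$ the cocycle is analytically conjugate to a cocycle of rotations. Hence the critical energies have measure zero, and \eqref{D} holds whenever $\log\|k\alpha\|=o(|k|)$. Moreover, subcritical one-frequency cocycles are almost reducible \cite{A2,Ge}.

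The difference between the local and the global theory shapes the applications. For example, Damanik, Li, You and Zhou \cite{DLYZ} use (almost) reducibility to show that purely absolutely continuous spectrum survives decaying perturbations with finite first moment. They obtain a global picture for $d=1$, while for $d\ge2$ their result on absolutely continuous spectrum is confined to small coupling. The question behind this restriction is whether the absolutely continuous spectrum of a multi-frequency operator always comes from reducibility, that is, whether \eqref{D} holds for $d\ge 2$. The renormalization of \cite{AK} is not available there; compare the discussion in \cite{CG}.

Two earlier negative results are close to this question. Bourgain \cite{B} showed that for $d=2$ the smallness of $v$ in the local theory cannot be independent of $\alpha$. His examples exhibit localization and are consistent with \eqref{D}. Avila \cite{A3} used repeated slow deformation to construct ergodic potentials with absolutely continuous spectrum that are not almost periodic or have unbounded eigenfunctions. Those potentials are not given by smooth functions on a finite-dimensional torus.

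\subsection{Failure of the Global Picture in the Multi-Frequency Case}

We answer the question in the negative.

\subsubsection{Smooth Sampling Functions}

\begin{theorem}\label{smooth}
Let $d\ge2$ and $\varepsilon>0$. There exist $\alpha\in\mathrm{DC}_d$, $v\in C^\infty(\T^d,\R)$ with $\|v\|_\infty<\varepsilon$, and a compact set $\cK\subset[-2,2]$ with $|\cK|>4-\varepsilon$, such that for every $E\in\cK$:
\begin{enumerate}
\item $\sup_{N,x}\|M_N(x)\|<\infty$. In particular, $L(E)=0$.
\item There is no Bloch wave. In particular, $E$ is not reducible.
\end{enumerate}
\end{theorem}

\subsubsection{Analytic Sampling Functions}

Consider the condition
\begin{equation}\label{SE}
\inf_{k\neq0}\ e^{|k|^s}\|k\cdot\alpha\|>0\qquad\text{for every }s>0.
\end{equation}
It is weaker than the Diophantine condition and much stronger than the Brjuno condition.

\begin{theorem}\label{analytic}
Let $d\ge2$ and $\varepsilon,h>0$. There exist $\alpha\in\R^d$ satisfying \eqref{SE}, an entire $v:\T^d\to\R$ with $|v|<\varepsilon$ on $|\Im z|\le h$, and a compact set $\cK\subset[-2,2]$ with $|\cK|>4-\varepsilon$, such that every $E\in\cK$ satisfies {\rm(1)} and {\rm(2)} above and is critical.
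\end{theorem}

\begin{corollary}\label{spectral}
In both theorems, for every $\theta$ and every real $g\in\ell^1(\Z)$, the restriction to $\cK$ of the canonical spectral measure of $H_{v,\alpha,\theta}+g$ is equivalent to Lebesgue measure. Nevertheless, none of the Aubry dual operators $\hat v*{}+2\cos2\pi(\vartheta+k\cdot\alpha)$ on $\ell^2(\Z^d)$ has an eigenvalue in $\cK$.
\end{corollary}

\begin{remark}
In both theorems, the scalar equation $f(x+\alpha)-f(x)=\varphi(x)-\int\varphi$ is always solvable in the regularity class in question. So this is not the familiar obstruction to reducibility at Liouville frequencies. There is no conflict with \cite{E} either, since $v$ is not small in terms of $\alpha$.
\end{remark}

\begin{remark}
The frequency is part of the construction, and its Diophantine exponent in Theorem~\ref{smooth} is large. We do not decide whether \eqref{D} holds for Lebesgue almost every $\alpha$, or when $v$ is analytic and $\alpha$ is Diophantine.
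\end{remark}

\begin{remark}
We describe the mechanism and the main difficulties. At stage $j$ the cocycle is almost conjugate to a rotation whose angle depends on a slow variable $k_j\cdot x$, where $\|k_j\cdot\alpha\|\asymp1/n_j$. Removing this dependence requires a rapidly oscillating conjugacy. In the new coordinates, a perturbation of low degree $P_j$ and size nearly $n_j^{-1/2}$ reaches the distant resonance $k_{j+1}$ at second order. This creates a new slow dependence, and the process repeats. The second frequency allows $|k_{j+1}|$ to be much smaller than $n_j$, which continued fractions forbid when $d=1$.

Successive conjugations go back to Anosov--Katok \cite{AnK}, and slow deformations were used in \cite{A3}. Here, however, the scales cannot be chosen as large as one likes, and a perturbation with few parameters has to serve most energies at once. We therefore choose it at random, and bound its effect from above and below up to powers of $P_j$. The upper bound comes from spectral averaging. The lower bound comes from a commutator identity which produces, for each energy, an explicit perturbation of low degree with the required effect.
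\end{remark}

Section~\ref{s2} fixes notation and states a quantitative theorem behind both results. Section~\ref{s3} constructs the frequency, and Section~\ref{s4} sets up the induction. The upper and lower bounds are proved in Sections~\ref{s5} and \ref{s6}. Section~\ref{s7} completes the proofs. The appendix contains a growth estimate that is used only to prove criticality.

\section{Preliminaries}\label{s2}

\subsection{Notation and Scales}

Until Section~\ref{s7} we take $d=2$. Put $e(t)=e^{2\pi it}$ and $e_k(x)=e(k\cdot x)$, and let $|k|$ be the maximum norm. The \emph{spectrum} of a trigonometric polynomial $f$ is the support of $\hat f$, and $|f|_1=\sum_k\|\hat f(k)\|$.

\begin{theorem}\label{main}
There is an absolute constant $A$ with the following property. Let $0<\varepsilon<1$. Let $P_j$ be integers and $n_j$ real numbers such that $n_0=1$, $P_0$ is large enough in terms of $\varepsilon$, and
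\begin{equation}\label{scales}
P_{j+1}\ge P_j^A,\qquad (n_jP_{j+1})^A\le n_{j+1}\le \exp(P_j^2)\qquad(j\ge0).
\end{equation}
Then there exist $\alpha\in\R^2$, a compact set $\cK\subset[-2,2]$ with $|\cK|>4-\varepsilon$, and real trigonometric polynomials $w_j$ of degree at most $P_j$ with $|w_j|_1\le n_j^{-1/2}P_{j+1}^{-1/800}$, such that the following hold for $v=\sum_jw_j$ and all $E\in\cK$.
\begin{enumerate}
\item $\|k\cdot\alpha\|\ge cn_j^{-5}$ for $0<|k|<n_j^{1/2}$.
\item $\sup_{N,x}\|M_N(x)\|\le C$.
\item With $N_j=\lfloor n_j^{1/4}\rfloor$, we have $\sum_{|k|\le \sqrt{N_j}}\|\widehat{M_{N_j}}(k)\|^2\to0$ as $j\to\infty$.
\end{enumerate}
\end{theorem}

We set
\[
\Lambda_j=P_{j+1}^{1/400},\qquad R_j=n_{j+1}/n_j,\qquad \delta_j(t)=\|t\|+1/n_j .
\]
Multiplicative constants $C,c>0$ depend only on $\varepsilon$. \emph{A constant $C$ in an exponent is absolute and independent of $A$.} Only finitely many such exponents occur, and $A$ is chosen large in terms of them. Thus we may always use
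\[
P_j^C\le\Lambda_j,\qquad (n_jP_{j+1})^C\le R_j .
\]
The number $P_0$ is chosen last.

\subsection{Matrices}

Let $E_{pq}$ be the matrix units, $\sigma=\diag(1,-1)$ and $D_t=\diag(e(t/2),e(-t/2))$. Let $X^\dagger$ be the adjugate of $X$, so $X^\dagger X=(\det X)I$. Let $\mathbb S$ be the real algebra of matrices $\left(\begin{smallmatrix}a&b\\\bar b&\bar a\end{smallmatrix}\right)$.

We only use energies in $\mathcal I=\{\varepsilon/8\le|E|\le2-\varepsilon/8\}$. For these there is $B_0\in\mathrm{SL}(2,\C)$, continuous in $E$, with
\[
B_0^{-1}M_2(\R)B_0=\mathbb S,\qquad B_0^{-1}S_E^0B_0=D_{\rho_0},\qquad E=2\cos\pi\rho_0 .
\]
Note that $S_E^{v+w}=S_E^v(I+wE_{21})$. The next lemma says that perturbations of this form are general, modulo coboundaries. It is a linear version of a well-known device; compare \cite{ABD}.

\begin{lemma}\label{form}
Let $E\in\mathcal I$, and let $v$ be a trigonometric polynomial of degree at most $D$ with $|v|_1\le|E|/2$. Put $S=S_E^v$ and $\cT_SX=S^{-1}X(\cdot+\alpha)S$. For every traceless trigonometric polynomial $V$ and every integer $r\ge1$, there are a scalar $w$ and a traceless $V'$ such that
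\[
|V-wE_{21}-(\cT_S-1)V'|_1\le C2^{-r}|V|_1,\qquad |w|_1+|V'|_1\le C|V|_1 .
\]
The spectra of $w$ and $V'$ lie within distance $(r+3)D$ of that of $V$.
\end{lemma}

\begin{proof}
With $u=E-v$ and $f^+=f(\cdot+\alpha)$, we have
\[
\cT_S(fE_{21})=f^+(u\sigma-E_{12}+u^2E_{21}),\qquad \cT_S(fE_{12})=-f^+E_{21}.
\]
Use the first identity with $f^+=V_{11}E^{-1}\sum_{i<r}(v/E)^i$ to remove the diagonal of $V$, up to the stated error. Then use the second to remove the $(1,2)$ entry.
\end{proof}

We also need a case of the Remez inequality \cite{BG}. If a real polynomial $p$ of degree at most two in two variables has a coefficient of modulus at least $1$, then
\begin{equation}\label{remez}
|\{u\in[-1,1]^2:|p(u)|\le\delta\}|\le C\sqrt\delta\qquad(\delta>0).
\end{equation}

\section{The Frequency}\label{s3}

For $k=(k^{(1)},k^{(2)})$ and a number $\xi$ to be chosen, put $\lambda(k)=k^{(1)}$ and $\mu(k)=k^{(2)}-\xi k^{(1)}$. Our conjugacies will have spectrum in the thin rectangles
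\[
\cB_j(T)=\{k\in\Z^2:|\lambda(k)|\le Tn_j,\ |\mu(k)|\le T\}.
\]
The nonconstant modes of $w_j$ will lie in $\Gamma_0=\{\pm(1,0)\}$ for $j=0$, and in
\[
\Gamma_j=\{k\in\Z^2:|\lambda(k)|\le P_j,\ P_j/8\le|\mu(k)|\le P_j/2\}\qquad(j\ge1).
\]

\begin{proposition}\label{freq}
There exist $\alpha\in\R^2$, $|\xi|\le1/100$, vectors $k_j\in\Z^2$ and numbers $\omega_j\equiv k_j\cdot\alpha\bmod 1$ with $1/2\le n_j\omega_j\le2$ $(j\ge1)$, such that the following hold with $\ell_j=|\lambda(k_{j+1})|$.
\begin{enumerate}[label={\rm(F\arabic*)}]
\item $k_1=(1,0)$, consecutive $k_j$ are linearly independent, and
\[
n_j/P_j\le\ell_j\le n_j,\qquad \ell_{j+1}\le2\Lambda_j^{-20}R_j\ell_j,\qquad R_j|\mu(k_{j+1})|\le\Lambda_j^{130}.
\]
\item If $T\ge P_j$, an arc of length $1/n_j$ contains $k\cdot\alpha$ for at most $CT^2$ vectors $k\in\cB_j(T)$.
\item If $P_j\le T\le R_j^{1/10}$ and $k\in\cB_j(T)\setminus\Z k_{j+1}$, then $\|k\cdot\alpha\|\ge c/(T^4n_j)$.
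\item For $j\ge1$ and $\rho\in\R$ there is $l\in\Z^2$ with
\[
\|l\cdot\alpha+\rho\|\le\Lambda_{j-1}^{-40}/n_j,\qquad|\lambda(l)|\le\ell_j,\qquad|\mu(l)-0.3P_j|\le P_j^{1/2}.
\]
\item For $J\ge1$ and $\gamma\in\Gamma_J$ we have $\prod_{j<J}\mathcal D_j(\gamma)\le P_J^{60}$, where
\[
\mathcal D_j(\gamma)=\max_{k\in\cB_j(P_j^8)}\frac{\delta_j((k+\gamma)\cdot\alpha)}{\delta_{j+1}((k+\gamma)\cdot\alpha)}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, $o(1)$ tends to zero as $P_0\to\infty$, uniformly in $j$. We work in $\Z^3=\Z\times\Z^2$ and look for the linear form $\nu(k^{(0)},k)=k^{(0)}+k\cdot\alpha$. The forms $\lambda,\mu$ ignore $k^{(0)}$.

\medskip\noindent\textbf{Step 1: A sequence of bases.}
We construct bases $(\ba_j,\bb_j,\bc_j)$ of $\Z^3$, starting from the standard one. Put $\ell_j=|\lambda(\bb_j)|$ and $Q_j=n_j/\ell_j$. Define $\mu_j(k)=k^{(2)}-\xi_jk^{(1)}$ by $\mu_j(\bb_j)=0$. Let $\mathcal C_j$ be the cone of linear forms $\nu$ with $0\le\nu(\bb_j),\nu(\bc_j)\le\nu(\ba_j)$. We maintain the following properties:
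\begin{itemize}
\item $1\le Q_j\le P_j$, $\ \lambda(\ba_j)=o(\ell_j)$, $\ |\lambda(\bc_j)|\le2\ell_j$, and $\mu_j(\ba_j)=o(1)$;
\item the cones are nested, and $n_j\nu(\ba_j)=\nu(\ba_0)\prod_{i<j}(1+O(R_i^{-1/2}))$ for $\nu\in\mathcal C_j$.
\end{itemize}
The forms $\nu,\lambda,\mu_j$ have determinant $\nu(\ba_0)$. Taking $\nu\neq0$ with $\nu(\bb_j)=\nu(\bc_j)=0$ therefore gives $|\mu_j(\bc_j)|\asymp Q_j$.

We next choose $\beta_j\in[1/4,3/4]$. For $\gamma\in\Z^2$, let $d_j(\gamma)$ be the maximum of $1$ and of the numbers $\|z\beta_j\|^{-1}$ with
\begin{equation}\label{zrange}
z\in\Z\setminus\{0\},\qquad|z\mu_j(\bc_j)-\mu_j(\gamma)|\le2\Lambda_j .
\end{equation}
There are at most $C\Lambda_j$ such $z$, so $\int_0^1d_j(\gamma)^{1/2}d\beta_j\le C\Lambda_j$. Put
\[
\Xi_j=\sum_\gamma(1+|\gamma|)^{-3}\prod_{i<j}d_i(\gamma)^{1/2}.
\]
By Markov's inequality we can choose $\beta_j$ so that
\begin{equation}\label{beta}
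\Xi_{j+1}\le C\Lambda_j\Xi_j,\qquad \|z\beta_j\|\ge\frac1{100z^2}\quad(z\ne0);
\end{equation}
the second condition excludes a set of measure less than $1/25$.

Let $p/q$ be the first convergent of $\beta_j$ with $q\ge\Lambda_j^{20}$, and let $p'/q'$ be the next one. By \eqref{beta}, $q\le C\Lambda_j^{40}$ and $q'\le C\Lambda_j^{80}$. Define a new basis by $\ba_{j+1}=\bb_j$ and
\[
\bb_{j+1}=q\bc_j-p\ba_j-\lfloor R_j(q\beta_j-p)\rfloor\bb_j,\qquad
\bc_{j+1}=q'\bc_j-p'\ba_j-\lfloor R_j(q'\beta_j-p')\rfloor\bb_j .
\]
Since $pq'-p'q=\pm1$, every nonzero $\nu\in\mathcal C_{j+1}$ satisfies
\begin{equation}\label{ratio}
(\nu(\ba_j),\nu(\bc_j))/\nu(\bb_j)=R_j(1,\beta_j)+O(\Lambda_j^{80}).
\end{equation}
This gives the second property at level $j+1$.

We have $1/(2q')\le|q\beta_j-p|\le1/q'$ and $|q'\beta_j-p'|\le|q\beta_j-p|$. Hence
\[
\ell_{j+1}=(1+o(1))R_j|q\beta_j-p|\,\ell_j,\qquad|\lambda(\bc_{j+1})|\le2\ell_{j+1},\qquad Q_j\le Q_{j+1}\le\Lambda_j^{82}.
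\]
Also $|\mu_j(\bb_{j+1})|\asymp qQ_j$. Thus $0<|\xi_{j+1}-\xi_j|\le\Lambda_j^{125}/n_{j+1}$, and $|\mu_{j+1}(\ba_{j+1})|\le\Lambda_j^{125}/R_j$. This closes the induction.

Take $\nu\in\bigcap_j\mathcal C_j$ with $\nu(\ba_0)=1$; it exists by compactness and defines $\alpha$. Put $\xi=\lim\xi_j$ and $\omega_j=\nu(\ba_j)$, and let $k_j$ be the $\Z^2$-component of $\ba_j$. Since $|\xi-\xi_j|\le\Lambda_j^{130}/n_{j+1}$, (F1) follows.

\medskip\noindent\textbf{Step 2: Proof of {\rm(F2)--(F4)}.}
In the coordinates $(\nu/\omega_j,\lambda/\ell_j,\mu/Q_j)$, the basis matrix and its inverse are bounded by absolute constants. In (F2) we count lattice points in a box with sides $O(1)$, $2TQ_j$ and $2T/Q_j$. This gives the claim.

For (F3) we may assume that $k$ has a lift $x\ba_j+y\bb_j+z\bc_j$ with $|\nu|\le\omega_j$. Then $|x|,|y|,|z|\le CT^2$ and $(x,z)\ne0$. By \eqref{ratio} and \eqref{beta},
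\begin{equation}\label{lift}
|\nu|/\omega_j=|x+z\beta_j|+O(T^2\Lambda_j^{80}/R_j)\ge\tfrac12|x+z\beta_j|\ge cT^{-4}.
\end{equation}

For (F4), start with a lattice point at bounded rescaled distance from $(\nu,\lambda,\mu)=(-\rho,0,0.3P_j)$. By \eqref{beta}, the points $z\beta_j$ with $|z|\le C\delta^{-2}$ are $\delta$-dense modulo one. So adding $x\ba_j+z\bc_j$ with $|x|,|z|\le C\Lambda_{j-1}^{80}$ achieves $|\nu+\rho|\le\frac12\Lambda_{j-1}^{-40}/n_j$. Adding $y\bb_j$ with $|y|\le C\Lambda_{j-1}^{80}$ then restores $|\lambda|\le\ell_j$, and changes $\nu$ by only $y\omega_{j+1}$. Altogether $\mu$ changes by at most $C\Lambda_{j-1}^{162}$.

\medskip\noindent\textbf{Step 3: Proof of {\rm(F5)}.}
Let $j_0$ be the first index with $R_{j_0}\ge P_J^{20}$. Since $\mathcal D_j\le R_j$, the levels $j<j_0$ contribute at most $P_J^{40}$.

Let $j_0\le j<J$ and $k\in\cB_j(P_j^8)$. Then $k+\gamma\in\cB_j(2P_J)$. It is not a multiple of $k_{j+1}$, because such multiples in $\cB_j(2P_J)$ have $|\mu|\le1$. So (F3) gives $\mathcal D_{j_0}(\gamma)\le CP_J^4$.

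For $j>j_0$, lift $k+\gamma$ as in Step 2. Now $|x\mu_j(\ba_j)|\le1$, because $R_{j-1}\ge P_J^{20}$. Hence
\[
|z\mu_j(\bc_j)-\mu_j(\gamma)|=|\mu_j(k)-x\mu_j(\ba_j)|\le2\Lambda_j<|\mu_j(\gamma)|.
\]
So $z$ satisfies \eqref{zrange}, and \eqref{lift} gives $\mathcal D_j(\gamma)\le Cd_j(\gamma)$. Finally, \eqref{beta} gives $\Xi_J\le P_J$, so $\prod_{j<J}d_j(\gamma)\le(1+|\gamma|)^6\Xi_J^2\le P_J^9$. Multiplying these bounds proves (F5).
\end{proof}

Part (1) of Theorem~\ref{main} follows from (F1) and from (F3) with $T=n_j$.

\section{The Inductive Scheme}\label{s4}

\subsection{The Random Potential}

Let $E$ be uniformly distributed on $\mathcal I$. Let $s_j$ and $t_{j,\gamma}$, $\gamma\in\Gamma_j$, be independent of $E$ and of each other. We require that $\Lambda_js_j$ and $\Lambda_jt_{j,\gamma}$ have one fixed smooth density supported in $[-1,1]$. Put
\begin{equation}\label{w}
w_j(x)=\frac{s_j}{n_j}+\frac1{\sqrt{n_j}}\sum_{\gamma\in\Gamma_j}t_{j,\gamma}(\cos2\pi\gamma\cdot x+\sin2\pi\gamma\cdot x),\qquad v_j=\sum_{i<j}w_i .
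\end{equation}
These $w_j$ obey the bounds in Theorem~\ref{main}. Let $\mathcal F_j$ be generated by $E$ and $w_0,\dots,w_{j-1}$.

The \emph{data of stage $j$} are a number $\rho_j$ and a trigonometric polynomial $B_j$ with values in $B_0\mathbb S$. They are $\mathcal F_j$-measurable and have the following properties.
\begin{enumerate}[label=(I\arabic*)]
\item $B_j$ has spectrum in $\cB_j(P_j^{1/2})$, $\|B_j\|_\infty\le\|B_0\|\prod_{i<j}(1+C/P_i)$, and
\[
\|\det B_j-1\|_\infty+\|B_j^\dagger(\cdot+\alpha)S_E^{v_j}B_j-D_{\rho_j}\|_\infty\le n_j^{-100}.
\]
\item For $j\ge1$, $B_j(x)=\tilde B_j(x)\diag(f_j,\bar f_j)(k_j\cdot x)$, where $\tilde B_j$ has spectrum in $\cB_{j-1}(\frac12P_{j-1}^8)$. The function $f_j$ is a trigonometric polynomial on $\T$ of degree at most $R_{j-1}/100$, and
\[
\|f_j-e(\psi_j/2)\|_{C^1}\le n_j^{-200},\qquad\psi_j(y+\omega_j)-\psi_j(y)=\phi_j(y)-\rho_j .
\]
Here $\phi_j,\psi_j$ are real trigonometric polynomials of degree at most $2P_{j-1}^8$, and $|\phi_j-\rho_{j-1}|_1\le1/(P_{j-1}n_{j-1})$.
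\end{enumerate}
At stage $0$ we use $B_0$ and $\rho_0$, for which both errors in (I1) vanish.

For a matrix function $X$, assign to the mode $k$ of the entry $(p,q)$ the \emph{frequency} $\nu_{pq}(k)=k\cdot\alpha+(p-q)\rho_j$. Frequencies add when matrices are multiplied. Define
\[
\|X\|_{j,\pm}^2=\sum_{p,q,k}|\hat X_{pq}(k)|^2\,\delta_j(\nu_{pq}(k))^{\pm1},\qquad W_j=B_j^\dagger E_{21}B_j .
\]
For $j\ge1$, let $J_{j,m}$ be the Fourier coefficients of $f_j^2$, and put
\[
\mathfrak m_j=\sum_m|J_{j,m}|^2\,\mathrm{Dirac}(\rho_j+m\omega_j),\qquad K_j=P_jn_{j-1}.
\]
We view $\mathfrak m_j$ as a measure on $\T$. Let $\Omega_{-1}$ be the whole probability space. Let $\Omega_j\subset\Omega_{j-1}$ be the event on which:
\begin{enumerate}[label=(G\arabic*)]
\item $\|k\cdot\alpha+\rho_j\|\ge P_j^{-18}/n_j$ for all $k\in\cB_j(P_j^8)$;
\item $\|e_\gamma W_j\|_{j,-}\le P_j^{40}$ for all $\gamma\in\Gamma_j$;
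\item for $j\ge1$: $\mathfrak m_j\{\tau:\|\tau-k\cdot\alpha\|\le1/n_j\}\le n_j^{-1/2}$ for all $|k|\le2K_j$;
\item for $j\ge1$: $|\phi_j'(y)|\ge\Lambda_{j-1}^{-3}/n_{j-1}$ outside a set of $y$ of measure at most $1/P_{j-1}$.
\end{enumerate}
We now construct the data of stage $j+1$ on $\Omega_j$, for \emph{all} values of $w_j$. In the rest of this section we drop the index $j$ and write $\cB=\cB_j(P^8)$.

\subsection{A Normal Form}

\begin{lemma}\label{product}
If $Y$ has spectrum in $\cB$, then for all $X$,
\[
\|XY\|_-+\|YX\|_-\le P^C\sqrt n\,\|Y\|_+\|X\|_-,\qquad|Y|_1\le P^C\sqrt n\,\|Y\|_+ .
\]
\end{lemma}

\begin{proof}
By (F2) and \eqref{scales}, $\sup_\tau\sum_{k\in\cB}\delta(k\cdot\alpha+\tau)^{-1}\le CP^{16}n\log(2n)\le P^Cn$. The second bound follows by Cauchy--Schwarz. For the first, duality reduces us to the sums
\[
\sum_{k\in\Z^2,\,k'\in\cB}a(k)\,b(k')\,c(k+k')\Big(\frac{\delta(\nu)}{\delta(\nu')\delta(\nu+\nu')}\Big)^{1/2}.
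\]
Here $a,b,c$ are nonnegative unit vectors in $\ell^2$, and $\nu,\nu'$ are the frequencies of $k,k'$. The fraction is at most $\delta(\nu')^{-1}+\delta(\nu+\nu')^{-1}$. Apply Cauchy--Schwarz, grouping this weight with $a(k)$.
\end{proof}

Let $\cT X=D_\rho^{-1}X(\cdot+\alpha)D_\rho$. This operator multiplies a mode of frequency $\nu$ by $e(\nu)$. Call the diagonal modes with $k\in\Z k_{j+1}$ \emph{resonant}, and let $\cR$ be the projection onto them. Let $\cG$ be $(\cT-1)^{-1}$ on the nonresonant modes in $\cB$, and zero on all other modes. By (F3) and (G1),
\begin{equation}\label{G}
\|\cG X\|_+\le P^C\|X\|_-,\qquad\|\cG X\|_2\le P^Cn\|X\|_2 .
\end{equation}

The elimination of nonresonant terms below is standard (compare \cite{HY}). The norms are chosen so that it applies to perturbations of size nearly $n^{-1/2}$.

\begin{lemma}\label{normal}
There is an absolute $C_1$ with the following property. Let $F$ have spectrum in $\cB_j(2P)$, with $\sqrt n\|F\|_-\le P^{-C_1}$. Then there are $Y$ and $Z=\cR Z$ with spectra in $\cB_j(2P^4)$, depending polynomially on $F$, such that
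\begin{equation}\label{nf}
\|(I+F)(I+Y)-(I+\cT Y)(I+Z)\|_\infty\le2^{-P^3}.
\end{equation}
Moreover, $|Y|_1\le1/P$ and $|Z|_1\le P^{-2}/n$. Left and right multiplication by $Y$ or $Y^\dagger$ have norm at most $1/P$ for $\|\cdot\|_-$. If $F$ is $\mathbb S$-valued, so are $Y$ and $Z$. The linear term of $Z$ is $\cR F$. If this vanishes, the quadratic term is $\cR(F\,\cG F)$.
\end{lemma}

\begin{proof}
Put $X_1=F$. For $i\le P^3$ define recursively
\[
Y_i=\cG X_i,\qquad Z_i=\cR X_i,\qquad X_{i+1}=FY_i-\sum_{a=1}^{i}(\cT Y_a)Z_{i+1-a}.
\]
Then $X_i$ has spectrum in $\cB_j(2iP)$, so $(\cT-1)Y_i+Z_i=X_i$. Let $Y=\sum_{i\le P^3}Y_i$ and $Z=\sum_{i\le P^3}Z_i$. The expression in \eqref{nf} then contains only terms of order greater than $P^3$ in $F$.

By Lemma~\ref{product} and \eqref{G}, the numbers $x_i=\|X_i\|_-$ satisfy $x_i\le\Theta\sum_{a+b=i}x_ax_b$ for $i\ge2$, with $\Theta=P^C\sqrt n$. Hence $x_i\le x_1(4\Theta x_1)^{i-1}$. For large $C_1$, this gives \eqref{nf} and, by Lemma~\ref{product}, the bounds on $Y$.

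By (F1), $\cB$ contains at most $P^C$ resonant modes, and they have $\delta(\nu)\le2/n$. So $|Z|_1\le P^Cn^{-1/2}\|Z\|_-\le P^{-2}/n$. Finally, $\cT$, $\cR$ and $\cG$ preserve $\mathbb S$-valued functions.
\end{proof}

The matrix $Z$ is a diagonal trigonometric polynomial in $y=k_{j+1}\cdot x$ of degree at most $2P^5$. Let $\operatorname{Log}(1+z)$ be the Taylor polynomial of $\log(1+z)$ of degree $P^3$, and put
\[
\varphi[F](y)=\frac1{2\pi i}\big(\operatorname{Log}(1+Z_{11})-\operatorname{Log}(1+Z_{22})\big).
\]
It has degree at most $2P^8$, and $|\varphi[F]|_1\le1/(Pn)$.

\subsection{The Inductive Step}

Define $F$ by $B^\dagger(\cdot+\alpha)S_E^{v_{j+1}}B=D_\rho(I+F)$. It has spectrum in $\cB_j(2P)$ and is an affine function of $(s,t)$. By (I1),
\[
F=wW+O(n^{-100})\qquad\text{for }|s|,|t_\gamma|\le1,
\]
with no error if $j=0$. By (G2) and the trivial bound $\|W\|_-\le C\sqrt n$,
\[
\sqrt n\,\|wW\|_-\le P^C\max(|s|,|t_\gamma|).
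\]
So Lemma~\ref{normal} applies on a complex polydisc $|s|,|t_\gamma|\le P^{-C}$. This contains the range $|s|,|t_\gamma|\le1/\Lambda$ of the random variables. Put $\phi_{j+1}=\rho_j+\varphi[F]$ and $\rho_{j+1}=\int\phi_{j+1}$.

Let $G=I+Y$. Let $\Upsilon$ be the Taylor polynomial of $(1+z)^{-1/2}$ of degree $P^3$, evaluated at $z=\det(BG)-1$. Put $\tilde B_{j+1}=\Upsilon BG$; its spectrum lies in $\cB_j(7P^7)$. By \eqref{nf}, up to an error $O(2^{-P^3})$, this matrix has determinant one and conjugates $S_E^{v_{j+1}}$ to a positive multiple of $D_\rho(I+Z)$. That multiple must then be $D_{\phi_{j+1}(k_{j+1}\cdot x)}$, with the same error. Note that $2^{-P^3}\le n_{j+1}^{-200}$.

Solve the equation for $\psi_{j+1}$ in (I2) by Fourier series. This gives $|\psi_{j+1}'|_1\le CR/P$. Hence $|\Im\psi_{j+1}|\le CR/P^9$ on the strip $|\Im y|\le P^{-8}$. So the Fourier coefficients of $e(\psi_{j+1}/2)$ of index $|m|>R/100$ are at most $\exp(-|m|/P^8)$. Let $f_{j+1}$ be the truncation to $|m|\le R/100$.

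This defines $B_{j+1}$ as in (I2). It satisfies (I1), where (F1) gives the claim about the spectrum.

\medskip
We record how the new angle depends on the parameters. Put
\[
\Phi(y;s,t)=n\,\varphi[F](y),\qquad\Phi^0(y;s,t)=n\,\varphi[wW](y).
\]

\begin{lemma}\label{cauchy}
For $|s|,|t_\gamma|\le1/\Lambda$, the partial derivatives of $\Phi$ of order at most $4$ are bounded by $P^C$. Those of order at most $3$ differ by at most $P^{C-A/400}$ from the corresponding derivatives of $\Phi^0$ at $s=0$, $t=0$. Moreover, $\partial_s\Phi$ has constant sign and $c\le|\partial_s\Phi|\le C$.
\end{lemma}

\begin{proof}
The map $F\mapsto n\varphi[F]$ is bounded and holomorphic on the ball in Lemma~\ref{normal}. The first two claims follow from Cauchy's estimates, and from Bernstein's inequality in $y$.

At the origin, $\partial_s\Phi^0=(\pi i)^{-1}(\cR W)_{11}$. The matrix $W\in\mathbb S$ is nilpotent and has norm comparable to one. So $W_{11}$ is purely imaginary and $|W_{11}|=|W_{12}|\asymp1$. By continuity, $iW_{11}$ has constant sign. Finally, $(\cR W)_{11}$ is an average of translates of $W_{11}$.
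\end{proof}

\section{The Upper Bound}\label{s5}

The random constant $s_j$ plays the role of the energy in the classical spectral averaging argument.

\begin{lemma}\label{average}
On $\Omega_j$, every arc $\mathcal A\subset\T$ with $|\mathcal A|\ge1/n_{j+1}$ satisfies
\[
\mathbb E\big(\mathfrak m_{j+1}(\mathcal A)\,\big|\,\mathcal F_j\big)\le C\Lambda_jn_j|\mathcal A|.
\]
\end{lemma}

\begin{proof}
By (I2), we may replace $f_{j+1}^2$ by $e(\psi_{j+1})$ in the definition of $\mathfrak m_{j+1}$. Then for $N\ge0$,
\[
\int e(N\tau)\,d\mathfrak m_{j+1}(\tau)=\int_\T e\Big(\sum_{i=0}^{N-1}\phi_{j+1}(y+i\omega_{j+1})\Big)dy .
\]
Put $u=\Lambda_js_j$ and $\eta=1/(\Lambda_jn_j)$. By Lemma~\ref{cauchy}, the $u$-derivative of the sum is $N\eta H(u)$, where $|H|\asymp1$ and $|H'|,|H''|\le1$. Integrating by parts twice in $u$, we see that the conditional expectation of the integral is $O((1+N\eta)^{-2})$. Summing over $N$, the averaged measure has density at most $C/\eta$.
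\end{proof}

\begin{lemma}\label{propagate}
On $\Omega_j$, for every $\gamma\in\Z^2$,
\[
\mathbb E\big(\|e_\gamma W_{j+1}\|_{j+1,-}^2\,\big|\,\mathcal F_j\big)\le\Lambda_j^6\,\mathcal D_j(\gamma)\,\|e_\gamma W_j\|_{j,-}^2 .
\]
\end{lemma}

\begin{proof}
Write $b=\|e_\gamma W_j\|_{j,-}$ and note that $b\ge c$. The matrix
\[
\tilde W=\tilde B_{j+1}^\dagger E_{21}\tilde B_{j+1}=\Upsilon^2G^\dagger W_jG
\]
has spectrum in $\cB_j(P_j^8)$. Since $(\det G)I=G^\dagger G$, Lemma~\ref{normal} and (I1) show that multiplication by $\det(B_jG)-1$ has norm $O(1/P_j)$ for $\|\cdot\|_{j,-}$. Hence $\|e_\gamma\tilde W\|_{j,-}\le2b$ for all values of $w_j$.

The diagonal of $W_{j+1}$ is that of $\tilde W$, up to $O(n_{j+1}^{-100})$. It contributes at most $C\mathcal D_j(\gamma)b^2$.

The $(2,1)$ entry of $W_{j+1}$ is $\tilde W_{21}(x)f_{j+1}^2(k_{j+1}\cdot x)$. By (F1), each of its Fourier coefficients is a sum of at most $\Lambda_j$ products. By Cauchy--Schwarz, this entry contributes at most
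\[
\Lambda_j\sum_k\big|\widehat{\tilde W_{21}}(k)\big|^2\int\frac{d\mathfrak m_{j+1}(\tau)}{\delta_{j+1}((k+\gamma)\cdot\alpha+\tau)} .
\]
The measure $\mathfrak m_{j+1}$ has mass at most $2$ and is supported within $1/(10n_j)$ of $\rho_j$. Put $\tau_k=(k+\gamma)\cdot\alpha+\rho_j$. If $\|\tau_k\|\ge1/n_j$, the integral is at most $C/\delta_j(\tau_k)$. These terms contribute at most $C\Lambda_jb^2$.

The remaining $k\in\cB_j(P_j^8)$ form an $\mathcal F_j$-measurable set, which has at most $\Lambda_j$ elements by (F2). For each of them the squared coefficient is at most $Cb^2/n_j$. By Lemma~\ref{average}, the integral has conditional expectation at most $C\Lambda_jn_j\log n_{j+1}\le\Lambda_j^2n_j$. These terms contribute at most $C\Lambda_j^4b^2$. The $(1,2)$ entry is treated in the same way.
\end{proof}

\begin{proposition}\label{upper}
The probability that $\Omega_{j-1}$ occurs and one of {\rm(G1)--(G3)} fails at stage $j$ is at most $C/P_j$.
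\end{proposition}

\begin{proof}
For $j=0$, (G2) is trivial, and the claim for (G1) holds because $\rho_0$ has bounded density. Let $j\ge1$ and $\eta=1/(\Lambda_{j-1}n_{j-1})$.

Condition on $\mathcal F_{j-1}$ and all $t_{j-1,\gamma}$. By Lemma~\ref{cauchy}, $\rho_j$ then has density at most $C/\eta$ on an interval of length $C\eta$. By (F2), at most $CP_j^{16}\eta n_j$ vectors $k$ can violate (G1). Each does so with probability at most $CP_j^{-18}/(\eta n_j)$.

For $\gamma\in\Gamma_j$, iterating Lemma~\ref{propagate} and using (F5) gives
\[
\mathbb E\big(1_{\Omega_{j-1}}\|e_\gamma W_j\|_{j,-}^2\big)\le CP_j^{60}\prod_{i<j}\Lambda_i^6\le P_j^{61}.
\]
Markov's inequality and $\#\Gamma_j\le9P_j^2$ handle (G2). Similarly, by Lemma~\ref{average}, (G3) fails with probability at most $CK_j^3n_j^{-1/2}\le1/P_j$.
\end{proof}

\section{The Lower Bound}\label{s6}

\begin{proposition}\label{hessian}
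Let $j\ge1$. On $\Omega_j$, for every $y\in\T$ there are $\gamma,\gamma'\in\Gamma_j$ with
\[
|\partial_{t_\gamma}\partial_{t_{\gamma'}}\partial_y\Phi^0(y;0,0)|\ge P_j^{-C}.
\]
\end{proposition}

\begin{proof}
We drop the index $j$, except in $k_j$. We write $k'=k_{j+1}$, $\omega'=\omega_{j+1}$, $\Lambda_-=\Lambda_{j-1}$ and $R_-=R_{j-1}$. The sign $\approx$ denotes equality up to $O(n^{-50})$, in $L^2$ for functions. Let $S=S_E^{v_j}$ and $X^B=B^\dagger XB$. Then $(\cT_SX)^B\approx\cT X^B$ whenever $\|X\|_2\le C$.

Every function to which $\cG$ is applied below has spectrum in $\cB\cap\{|\mu|\ge2\}$, up to an error $O(n^{-100})$. By (F1) that set contains no resonant mode, so $\cG$ inverts $\cT-1$ there.

\medskip\noindent\textbf{Step 1: The quadratic term.}
For traceless $X,Y$ and $0<|h|\le2P^8$, put
\[
\cQ_h(X,Y)=\int e_{-hk'}\tr(\sigma XY)\,dx .
\]
This form is antisymmetric, since $XY+YX$ is scalar. If $w$ has spectrum in $\Gamma$, then $\cR(wW)=0$. So by Lemma~\ref{normal}, the quadratic term of $\partial_y\Phi^0$ at $s=0$ is
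\begin{equation}\label{quad}
n\sum_{h\neq0}h\,\cQ_h(wW,\cG(wW))\,e(hy).
\end{equation}
We use two properties of $\cQ_h$. First,
\begin{equation}\label{inv}
\cQ_h(\cT X,\cT Y)=e(h\omega')\cQ_h(X,Y),\qquad e(h\omega')=1+O(n^{-100}).
\end{equation}
Second, $B\sigma B^\dagger\approx\tilde B\sigma\tilde B^\dagger$, and the latter has spectrum in $|\lambda|\le K$. So for $\|X\|_2,\|Y\|_2\le C$,
\begin{equation}\label{supp}
\cQ_h(X^B,Y^B)\approx0\quad\text{if }|\lambda-h\lambda(k')|>K\text{ on the spectrum of }XY .
\end{equation}
Recall that $|\lambda(k')|=\ell\ge n/P$ is much larger than $K$.

Call a traceless $V$ \emph{low} if $|V|_1\le1$ and its spectrum lies in $\{|\lambda|\le2P,\ P/10\le|\mu|\le P\}$. For low $V,V'$, \eqref{supp} gives $\cQ_h(V^B,V'^B)\approx0$. Applying \eqref{inv} to $\cG V^B$ and $\cG V'^B$, and using $\cT\cG=\cG+1$, we get
\begin{equation}\label{sym}
\cQ_h(V^B,\cG V'^B)\approx\cQ_h(V'^B,\cG V^B).
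\end{equation}
Moreover, if $V'$ is replaced by $(\cT_S-1)V''$ with $V''$ low, both sides are $\approx0$.

\medskip\noindent\textbf{Step 2: Two explicit perturbations.}
Take $l$ from (F4), and let $\tau\equiv l\cdot\alpha+\rho$ be the representative nearest to zero. By (G1),
\[
P^{-18}\le n|\tau|\le\Lambda_-^{-40}.
\]
Put
\[
X_1=e_l\,BE_{21}B^\dagger,\qquad X_2=e_{k'-l}\,BE_{12}B^\dagger,\qquad\zeta_1=e(\tau),\qquad\zeta_2=e(\omega'-\tau).
\]
Then $\cT_SX_i=\zeta_iX_i+O(n^{-100})$. Let $\Pi$ be the Fourier projection onto $\{k:\lambda(k)\lambda(k')<0\}$, and define
\[
V_i=(\cT_S\Pi-\Pi\cT_S)X_i,\qquad U_i=(\Pi X_i)^B .
\]
Thus $V_i^B=(\cT-\zeta_i)U_i+O(n^{-100})$.

Since $v_j$ has degree at most $P_{j-1}$, the commutator $V_i$ has spectrum in $|\lambda|\le2P_{j-1}$. It involves only the modes of $X_i$ in that range. On the spectra of $X_i$ and $V_i$ we have $|\mu|=0.3P+O(P^{1/2})$. We claim that
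\begin{equation}\label{cost}
|V_i|_1\le P^C/\sqrt n .
\end{equation}

It suffices to bound $\int\tr(X_iV)$, where $V=e_{-k}V_0$, the mode $k$ is one of those just mentioned, and $V_0$ is a constant traceless matrix of norm one. Apply Lemma~\ref{form} with $r=\lceil200\log_2n\rceil$. By \eqref{scales} we have $(r+3)P_{j-1}\le P^{1/2}$, so the resulting $w$ has spectrum in $\Gamma$.

The coboundary term contributes $O(|\zeta_i-1|)=O(1/n)$, because the pairing $\int\tr(XY)$ is $\cT_S$-invariant. For $\gamma\in\Gamma$, the integral $\int e_\gamma\tr(X_1E_{21})=\int e_{l+\gamma}W_{12}$ is a Fourier coefficient of $e_\gamma W$ of frequency $-\tau$. By (G2) it is at most $P^{40}\sqrt{2/n}$. For $X_2$ the frequency is $\tau-\omega'$, and the same bound holds. This proves \eqref{cost}.

Now apply Lemma~\ref{form} to $V_i$ itself:
\[
V_i=w^{(i)}E_{21}+(\cT_S-1)V_i'+O(n^{-100}).
\]
Here $V_i'$ is low, $w^{(i)}$ has spectrum in $\Gamma$, and $|w^{(i)}|_1\le P^C/\sqrt n$. So $w^{(i)}$ has the form \eqref{w}, with $s=0$ and complex $t_\gamma$ satisfying $\sum|t_\gamma|\le P^C$. By Step 1, the polarization of \eqref{quad} at $(w^{(1)},w^{(2)})$ is
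\begin{equation}\label{polar}
n\sum_{h\ne0}h\,\mathcal M_h\,e(hy),\qquad\mathcal M_h\approx\cQ_h(V_1^B,\cG V_2^B).
\end{equation}
It therefore suffices to prove
\begin{equation}\label{goal}
|\mathcal M_1|\ge P^{-C}/n,\qquad|\mathcal M_h|\le n^{-7/6}\quad(h\ne0,1).
\end{equation}

\medskip\noindent\textbf{Step 3: An identity for $\mathcal M_h$.}
We have $\cG V_2^B\approx U_2+(1-\zeta_2)\cG U_2$. The first term does not contribute, that is, $\cQ_h(V_1^B,U_2)\approx0$. For $h>0$ this is \eqref{supp}. For $h<0$, \eqref{supp} allows us to replace $U_2$ by $X_2^B$. Then $\cQ_h((\cT-\zeta_1)U_1,X_2^B)\approx0$ by \eqref{inv}, because $\zeta_1\zeta_2=e(\omega')$.

Also by \eqref{inv}, $\cQ_h((\cT-1)U_1,\cG U_2)\approx-\cQ_h(\cT U_1,U_2)$. Therefore
\begin{equation}\label{ident}
\mathcal M_h\approx(1-\zeta_2)\Big[(1-\zeta_1)\cQ_h(U_1,\cG U_2)-\cQ_h(\cT U_1,U_2)\Big].
\end{equation}
By \eqref{G}, the bracket is a bilinear form in $(U_1,U_2)$ of norm at most $P^C$ on $L^2$. For $h=1$, its second term is $\approx0$ by \eqref{supp} and the definition of $\Pi$.

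\medskip\noindent\textbf{Step 4: Evaluation.}
By (I2),
\[
X_1=\tilde BE_{21}\tilde B^\dagger\sum_m\bar J_m\,e_{l-mk_j},\qquad X_2=\tilde BE_{12}\tilde B^\dagger\sum_mJ_m\,e_{k'-l+mk_j}.
\]
Let $I_1$ be the set of $m$ for which $\Pi$ keeps the mode $l-mk_j$. Define $I_2$ likewise for $k'-l+mk_j$. These sets are half-lines. By (F1), their endpoints have modulus at most $5\Lambda_-^{-20}R_-$.

The matrix prefactors have spectrum in $|\lambda|\le K$. So $\Pi$ keeps or kills the whole $m$th term, unless the displayed mode $k$ has $|\lambda(k)|\le K$. There are at most $3K$ such $m$. For them $|k|\le2K$, and $\rho+m\omega$ lies within $1/n$ of $\pm k\cdot\alpha$ modulo one. Hence $|J_m|\le n^{-1/4}$ by (G3). It follows that, in $L^2$,
\[
U_1=\chi_1(k_j\cdot x)\,e_lE_{21}+O(n^{-1/5}),\qquad U_2=\chi_2(k_j\cdot x)\,e_{k'-l}E_{12}+O(n^{-1/5}),
\]
where
\[
\chi_1(y)=f(y)^2\sum_{m\in I_1}\bar J_me(-my),\qquad\chi_2(y)=\bar f(y)^2\sum_{m\in I_2}J_me(my).
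\]
These functions have degree at most $R_-/25$ and $L^2$ norm at most $2$. Their means are $p_i=\sum_{m\in I_i}|J_m|^2$.

We claim that $p_i\ge\Lambda_-^{-15}$. By (G4) and (I2),
\[
\|\phi-\rho\|_2\ge\|\phi'\|_2^2/\|\phi''\|_2\ge\Lambda_-^{-7}/n_{j-1}.
\]
So $\|\psi'\|_2\ge\|\phi-\rho\|_2/\omega\ge\frac12\Lambda_-^{-7}R_-$. Next,
\[
\sum|J_m|^2\approx1,\qquad\sum m|J_m|^2\approx\int\psi'=0,\qquad\sum m^2|J_m|^2\approx\|\psi'\|_2^2 .
\]
Thus, under the weights $|J_m|^2$, the variable $m/R_-\in[-1,1]$ has mean $\approx0$ and second moment at least $\Lambda_-^{-14}/5$. Its positive and negative parts each have mean at least $\Lambda_-^{-14}/11$. So each of the sets $\{\pm m>\Lambda_-^{-15}R_-\}$ has weight at least $\Lambda_-^{-15}$. Each $I_i$ contains one of them, which proves the claim.

Insert the main terms of $U_1,U_2$ into the bracket in \eqref{ident}. The error is at most $P^Cn^{-1/5}$. For $h\ne1$ the main terms give zero, because $k_j$ and $k'$ are linearly independent. Since $|1-\zeta_2|\le C/n$, the second bound in \eqref{goal} follows.

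For $h=1$, the first term of the bracket becomes
\[
-(1-\zeta_1)\sum_m\frac{\hat\chi_1(-m)\hat\chi_2(m)}{\zeta_2e(m\omega)-1}.
\]
The term $m=0$ has modulus at least $p_1p_2/2\ge\Lambda_-^{-30}/2$. For the other terms, $1/(2n)\le|m\omega|\le1/10$, so their sum is at most $Cn|\tau|\le C\Lambda_-^{-40}$. Hence $|\mathcal M_1|\ge c|\tau|\Lambda_-^{-30}\ge P^{-C}/n$. This proves \eqref{goal}.
\end{proof}

\begin{corollary}\label{lower}
For $j\ge0$, the probability that $\Omega_j$ occurs and {\rm(G4)} fails at stage $j+1$ is at most $1/P_j$.
\end{corollary}

\begin{proof}
Condition on $\mathcal F_j$, drop the index $j$, and fix $y$. For $j\ge1$, take $\gamma,\gamma'$ from Proposition~\ref{hessian}. For $j=0$, the linear term of $\Phi^0$ is $(\pi i)^{-1}W_{11}w_0(y)$, with $W$ constant. So $|\partial_{t_\gamma}\partial_y\Phi^0(y;0,0)|\ge c$ for some $\gamma\in\Gamma_0$.

In both cases, freeze all variables except two $t$-variables that include the ones just named. Expand $\partial_y\Phi(y)$ to second order in these two variables, rescaled by $\Lambda$. By Lemma~\ref{cauchy}, the Taylor polynomial has a coefficient of modulus at least $P^{-C}\Lambda^{-2}$, and the remainder is at most $P^C\Lambda^{-3}$. By \eqref{remez},
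\[
\mathbb P\big(|\partial_y\Phi(y)|<\Lambda^{-3}\,\big|\,\mathcal F_j\big)\le P^C\Lambda^{-1/2}\le P^{-2}.
\]
Integrate over $y$ and apply Markov's inequality.
\end{proof}

\section{Completion of the Proofs}\label{s7}

\subsection{Proof of Theorem \ref{main}}

By Proposition~\ref{upper} and Corollary~\ref{lower}, the event $\bigcap_j\Omega_j$ has probability at least $1-C/P_0$. By Fubini's theorem, there is a realization of $(w_j)$ for which it holds on a compact set $\cK$ of energies with $|\cK|>4-\varepsilon$. Fix this realization and $E\in\cK$.

Let $M_N^{(j)}$ be the transfer matrices of $v_j$. By (I1), for $N\le n_j$,
\begin{equation}\label{transfer}
M_N^{(j)}(x)=B_j(x+N\alpha)D_{N\rho_j}B_j^\dagger(x)+O(n_j^{-99}).
\end{equation}
Letting $j\to\infty$ with $N$ fixed proves (2).

For (3), take $N=N_j$. All $o(1)$ terms now refer to $j\to\infty$. Since $\|v-v_j\|_\infty\le n_j^{-1/2}$, telescoping gives $M_N=M_N^{(j)}+o(1)$. By (I2),
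\[
N\rho_j+\psi_j(y+N\omega_j)-\psi_j(y)=\sum_{i<N}\phi_j(y+i\omega_j)=N\phi_j(y)+o(1).
\]
So \eqref{transfer} becomes
\[
M_N(x)=\tilde B_j(x+N\alpha)\,D_{N\phi_j(k_j\cdot x)}\,\tilde B_j^\dagger(x)+o(1),
\]
uniformly in $x$.

Replace $x$ by $x+(u,0)$, where $0\le u\le N^{-3/4}$. By Bernstein's inequality, the factors $\tilde B_j$ change by $O(K_jN^{-3/4})=o(1)$. The angle changes by $Nu\lambda(k_j)\phi_j'(k_j\cdot x)+o(1)$. By (G4), the coefficient of $u$ has modulus at least $N^{7/8}$, outside a set of $x$ of measure $o(1)$.

Hence the average of $M_N(x+(u,0))$ over $u$ tends to zero in $L^2$. This averaging multiplies the modes $|k|\le\sqrt N$ by $1+o(1)$. This proves (3). \qed

\subsection{Proof of Theorems \ref{smooth} and \ref{analytic}}

First let $d=2$. For Theorem~\ref{smooth}, take $A$ to be an integer and put
\[
P_j=P_0^{A^j},\qquad n_{j+1}=(n_jP_{j+1})^{2A}.
\]
For $j\ge1$ we have $P_j^{2^jA}\le n_j$ and $n_{j+1}\le n_j^{4A}$. So \eqref{scales} holds for large $P_0$. Since $\sum_jP_j^rn_j^{-1/2}<\infty$ for every $r$, we have $v\in C^\infty$. For $n_{j-1}^{1/2}\le|k|<n_j^{1/2}$ with $j\ge2$, Theorem~\ref{main}(1) gives $\|k\cdot\alpha\|\ge c|k|^{-40A}$. Thus $\alpha$ is Diophantine.

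For Theorem~\ref{analytic}, put
\[
P_{j+1}=\lceil\exp(P_j^{3/2})\rceil,\qquad n_{j+1}=\exp(P_j^2).
\]
Again \eqref{scales} holds. Now $w_j$ has degree at most $P_j$ and $|w_j|_1\le\exp(-P_j^{3/2}/800)$. So $v$ is entire, and it is smaller than $\varepsilon$ on the given strip when $P_0$ is large. Moreover,
\[
\log n_j\le4\exp\big(2(\log n_{j-1})^{3/4}\big)=n_{j-1}^{o(1)},
\]
so Theorem~\ref{main}(1) gives \eqref{SE}.

For $d>2$, keep the same $v$ and append a vector $\alpha'\in\R^{d-2}$ to $\alpha$. By Borel--Cantelli, almost every $\alpha'$ satisfies $\|k\cdot\alpha+k'\cdot\alpha'\|\ge c(|k|+|k'|)^{-d-1}$ whenever $k'\ne0$. So the arithmetic conditions persist. The transfer matrices do not change.

Let $E\in\cK$. Claim (1) is Theorem~\ref{main}(2). Suppose that $U$ is a Bloch wave. Then
\begin{equation}\label{bloch}
M_N(x)U(x)=\zeta^NU(x+N\alpha).
\end{equation}
The matrices $M_N^{\pm1}$ are uniformly bounded. So recurrence gives $|\zeta|=1$, and ergodicity gives $U\in L^\infty$. The right side of \eqref{bloch} then stays in a compact subset of $L^2$ that does not contain $0$. But by Theorem~\ref{main}(2) and (3), the left side tends weakly to zero along $N_j$. This contradiction proves claim (2).

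Finally, suppose that some $E\in\cK$ in Theorem~\ref{analytic} is subcritical. By Lemma~\ref{growth} below, $\|\hat M_N(k)\|\le\exp(CN^{1/5}-c|k|)$. So the modes $|k|>\sqrt N$ of $M_N$ tend to zero in $L^2$. Together with Theorem~\ref{main}(3), this contradicts $\|M_N(x)\|\ge1$. \qed

\subsection{Proof of Corollary \ref{spectral}}

By Gronwall's inequality, bounded transfer matrices stay bounded under an $\ell^1$ perturbation. On a set of energies where all solutions are bounded, the canonical spectral measure is equivalent to Lebesgue measure \cite{GP,S}. This proves the first claim.

An eigenvector $\hat u\in\ell^2(\Z^d)$ of a dual operator would give the Bloch wave $(u(x),e(-\vartheta)u(x-\alpha))$, where $u=\sum\hat u_ke_k$. This proves the second claim. \qed

\appendix
\section{Growth at Subcritical Energies}

The argument below is a four-point version of the avalanche principle of Goldstein--Schlag \cite{GS}. See \cite{O} for the relation of that principle to hyperbolic geometry. Constants in this appendix depend on the cocycle.

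\begin{lemma}\label{growth}
Let $v$ be entire and let $\alpha$ satisfy \eqref{SE}. If the Lyapunov exponent of $S_E^v(\cdot+iy)$ vanishes for $|y|<h$, then $\log\|M_N(z)\|\le CN^{1/5}$ for $|\Im z|\le h/4$.
\end{lemma}

\begin{proof}
The function $u_N=\log\|M_N\|$ is nonnegative and plurisubharmonic. Let $a_N(y)$ and $b_N(y)$ be the mean and the standard deviation of $u_N(\cdot+iy)$ on $\T^d$.

For $g_i\in\mathrm{SL}(2,\C)$, the number $r_{ij}=\|g_ig_j^{-1}\|$ is the maximum of $|\det(g_i^{-1}\eta,g_j^{-1}\eta')|$ over unit vectors $\eta,\eta'$. So the Pl\"ucker identity gives $r_{13}r_{24}\le r_{12}r_{34}+r_{14}r_{23}$.

Apply this to the transfer matrices at the times $0,N,2N,3N$, and then at $0,N,3N,4N$. Take logarithms and integrate. With $\epsilon_N=1+10\sum_{i=1}^4b_{iN}$, we get
\[
2a_{2N}\le\max(2a_N,\,a_{3N}+a_N)+\epsilon_N,\qquad2a_{3N}\le\max(2a_N,\,a_{4N}+a_{2N})+\epsilon_N .
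\]
Put $\Delta_N=\max(a_{2N}-a_N,0)$. If $\Delta_N>\epsilon_N$, these inequalities give $a_{3N}\ge a_N+2\Delta_N-\epsilon_N$ and then $\Delta_{2N}\ge2\Delta_N-3\epsilon_N$. So in all cases $\Delta_N\le\frac12\Delta_{2N}+\frac32\epsilon_N$. Since $\Delta_N=o(N)$,
\begin{equation}\label{AP}
\Delta_N\le\tfrac32\sum_{i\ge0}2^{-i}\epsilon_{2^iN}.
\end{equation}

Let $s_N(r)$ be the $L^2$ norm of $u_N$ on $|\Im z|<r$, where $h/2\le r\le h$. It is subadditive in $N$. By Caccioppoli's inequality for nonnegative subharmonic functions, the $L^2$ norm of $\nabla u_N$ on $|\Im z|<r-\delta$ is at most $Cs_N(r)/\delta$. This controls the modes $|k|>T$ of $u_N$. The modes $0<|k|\le T$ are controlled by $|u_N(z+\alpha)-u_N(z)|\le C$ and \eqref{SE}, with $s=1/10$. Taking $T=(\log 2N)^5$, we obtain
\[
\|b_N\|_{L^2(|y|<r-\delta)}\le\frac{Cs_N(r)}{\delta(\log 2N)^5}+CN^{1/5}.
\]
Insert this into \eqref{AP} with $N=2^p$ and $\delta=h/(4p^2)$, and use $s_{iN}\le is_N$. This gives
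\[
s_{2N}(r-\delta)\le(1+Cp^{-2})\,s_N(r)+CN^{1/5}.
\]
Since $\sum_ph/(4p^2)<h/2$, iteration yields $s_N(h/2)\le CN^{1/5}$ for dyadic $N$. By subadditivity the same holds for all $N$. The sub-mean value inequality finishes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AnK} D. Anosov, A. Katok, New examples in smooth ergodic theory. Ergodic diffeomorphisms, \emph{Trans. Moscow Math. Soc.} 23 (1970).
\bibitem{A1} A. Avila, Global theory of one-frequency Schr\"odinger operators, \emph{Acta Math.} 215 (2015).
\bibitem{A3} A. Avila, On the Kotani--Last and Schr\"odinger conjectures, \emph{J. Amer. Math. Soc.} 28 (2015).
\bibitem{A2} A. Avila, KAM, Lyapunov exponents, and the spectral dichotomy for typical one-frequency Schr\"odinger operators, arXiv:2307.11071.
\bibitem{ABD} A. Avila, J. Bochi, D. Damanik, Cantor spectrum for Schr\"odinger operators with potentials arising from generalized skew-shifts, \emph{Duke Math. J.} 146 (2009).
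\bibitem{AFK} A. Avila, B. Fayad, R. Krikorian, A KAM scheme for $\mathrm{SL}(2,\R)$ cocycles with Liouvillean frequencies, \emph{Geom. Funct. Anal.} 21 (2011).
\bibitem{AK} A. Avila, R. Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles, \emph{Ann. of Math.} 164 (2006).
\bibitem{B} J. Bourgain, On the spectrum of lattice Schr\"odinger operators with deterministic potential II, \emph{J. Anal. Math.} 88 (2002).
\bibitem{BG} Yu. Brudnyi, M. Ganzburg, On an extremal problem for polynomials in $n$ variables, \emph{Math. USSR Izv.} 7 (1973).
\bibitem{CG} A. Cai, L. Ge, Reducibility of finitely differentiable quasi-periodic cocycles and its spectral applications, arXiv:1712.09041.
\bibitem{DLYZ} D. Damanik, X. Li, J. You, Q. Zhou, Stability of spectral types of quasi-periodic Schr\"odinger operators with respect to perturbations by decaying potentials, arXiv:2212.03113.
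\bibitem{DS} E. Dinaburg, Ya. Sinai, The one-dimensional Schr\"odinger equation with a quasiperiodic potential, \emph{Funct. Anal. Appl.} 9 (1975).
\bibitem{E} L. H. Eliasson, Floquet solutions for the 1-dimensional quasi-periodic Schr\"odinger equation, \emph{Comm. Math. Phys.} 146 (1992).
\bibitem{FK} B. Fayad, R. Krikorian, Rigidity results for quasiperiodic $\mathrm{SL}(2,\R)$-cocycles, \emph{J. Mod. Dyn.} 3 (2009).
\bibitem{Ge} L. Ge, On the almost reducibility conjecture, arXiv:2306.16376.
\bibitem{GP} D. Gilbert, D. Pearson, On subordinacy and analysis of the spectrum of one-dimensional Schr\"odinger operators, \emph{J. Math. Anal. Appl.} 128 (1987).
\bibitem{GS} M. Goldstein, W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, \emph{Ann. of Math.} 154 (2001).
\bibitem{HY} X. Hou, J. You, Almost reducibility and non-perturbative reducibility of quasi-periodic linear systems, \emph{Invent. Math.} 190 (2012).
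\bibitem{O} E. Oreg\'on-Reyes, The avalanche principle and negative curvature, \emph{Math. Proc. Cambridge Philos. Soc.} 171 (2021).
\bibitem{S} B. Simon, Bounded eigenfunctions and absolutely continuous spectra for one-dimensional Schr\"odinger operators, \emph{Proc. Amer. Math. Soc.} 124 (1996).
\end{thebibliography}
\end{document}
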